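\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsfonts,amsthm,amssymb,mathtools}
\usepackage{hyperref}
\hypersetup{colorlinks=true,linkcolor=teal,citecolor=magenta}

\def\CC{\widehat{\mathbb C}}
\def\oG{\overline{G}}
\def\BB{\mathcal B}
\def\eps{\varepsilon}
\DeclareMathOperator{\IMG}{IMG}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\area}{area}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\numberwithin{equation}{section}

\title[Rigidity of iterated monodromy groups]{Rigidity of iterated monodromy groups of rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the iterated monodromy group of a non-exceptional post-critically finite rational map, regarded as an abstract group, determines the dynamics on the Julia set up to iteration and the exchange of $A\circ B$ with $B\circ A$. If the Julia set is the sphere or a Sierpi\'nski carpet, the group determines the rational map itself, up to these two operations and complex conjugation. Along the way we show that isomorphisms between these groups preserve congruence subgroups.
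\end{abstract}

\maketitle

\section{Introduction}

A post-critically finite rational map $f$ gives rise to a finitely generated group $\IMG(f)$, its iterated monodromy group, which acts on the tree of preimages of a point. This action is self-similar, and Nekrashevych showed that the self-similar action determines the Julia set $J_f$ together with the dynamics of $f$ on it \cite[Theorem 6.4.4]{Nek05}. The isomorphism problem asks how much of this information survives when the tree is forgotten and only the abstract group is kept.

Some information can be lost. Call $f$ \emph{exceptional} if it is conjugate to $z^{\pm d}$, to a Chebyshev polynomial up to sign, or to a Latt\`es map. The groups of these maps are virtually abelian, and they do not even remember the degree. Completing the group also loses a great deal. Pink proved that, for a quadratic polynomial, the closure of $\IMG(f)$ in the congruence topology depends only on the period and preperiod of the critical point \cite{Pink}.

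The discrete groups have mostly been studied one example, or one family, at a time. Bartholdi and Nekrashevych described the groups of quadratic polynomials in \cite{BN08}. In \cite{Nek07}, Nekrashevych solved the isomorphism problem in a family of $3$-generated groups, and thereby distinguished the groups of the rabbit and the airplane. Radi showed in \cite{Radi}, which is our starting point, that $\IMG(z^2+i)$ is just-infinite and has finite quotients which are not seen by its closure. Recent work relates properties of a contracting group to the topology and the conformal dimension of its limit space \cite{MNZ,Nek26}. The closest general result known to us concerns a much larger group: for hyperbolic $f$, Nekrashevych recovers $(J_f,f)$ from a finitely presented group generated by $\IMG(f)$ and a Higman--Thompson group \cite{Nek18}. There the self-similarity is built into the group.

We show that $\IMG(f)$ alone suffices, for every non-exceptional map.

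\begin{Theorem}\label{thm:main}
Let $f$ and $g$ be post-critically finite rational maps, with $f$ non-exceptional. Suppose that $\IMG(f)$ and $\IMG(g)$ are isomorphic as abstract groups. Then there are integers $k,l\geq1$ and rational functions $A,B$ such that
$$g^l=A\circ B$$
and the self-similar actions of $f^k$ and $B\circ A$ are equivalent. In particular, $f^k$ and $B\circ A$ are topologically conjugate on their Julia sets.
\end{Theorem}

For large Julia sets the conclusion becomes conformal, in the manner of Mostow's theorem. Write $\bar f(z)=\overline{f(\bar z)}$.

\begin{Theorem}\label{thm:mostow}
In the situation of Theorem \ref{thm:main}, suppose that $J_f$ is the sphere or a Sierpi\'nski carpet. Then $A$ and $B$ can be chosen so that $g^l=A\circ B$ and $B\circ A$ is equal to $f^k$ or to $\bar f^k$.
\end{Theorem}

For instance, the Hausdorff dimension of a carpet Julia set is an invariant of the abstract group, because $J_{B\circ A}=A^{-1}(J_g)$.

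We do not claim a converse to Theorem \ref{thm:main} for arbitrary $A$ and $B$. We do obtain a classification when $g$ \emph{has only standard decompositions}, meaning that $g^l=A\circ B$ always implies $B=M\circ g^j$ with $j\geq 0$ and $M$ a M\"obius map. Every polynomial of prime degree has this property.

\begin{Theorem}\label{thm:iff}
Let $f$ and $g$ be post-critically finite rational maps, where $g$ is non-exceptional and has only standard decompositions. Then $\IMG(f)\simeq\IMG(g)$ if and only if some iterates $f^k$ and $g^l$ have equivalent self-similar actions. Moreover:
\begin{enumerate}
\item If $J_g$ contains no critical point, this holds if and only if some iterates $f^k$ and $g^l$ are topologically conjugate on their Julia sets.
\item If $J_g$ is the sphere or a Sierpi\'nski carpet, this holds if and only if some iterates $f^k$ and $g^l$ are conjugate by a M\"obius or anti-M\"obius map.
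\end{enumerate}
\end{Theorem}

Thus any map whose group is isomorphic to $\IMG(z^2+i)$ has an iterate that is conjugate, on its Julia set, to an iterate of $z^2+i$.

The proof of Theorem \ref{thm:main} has four steps.
\begin{enumerate}
\item Using Levin's theorem on symmetries of Julia sets \cite{Levin} and the Riemann--Hurwitz formula, we recover the boundary of the tree from the group. We also recover its levels, up to a bounded error.
\item An isomorphism then gives maps from the Schreier graphs of $f$ to those of $g$. Both families of graphs are drawn on the sphere. The maps need not respect the embeddings, but planarity still forces the images of the faces to have square-summable diameters.
\item A length--area argument, in the spirit of Schramm's transboundary extremal length \cite{Schramm}, shows that these maps induce only finitely many maps on monodromy groups.
\item Two levels on which the induced maps coincide produce $A$, $B$ and the conjugacy.
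\end{enumerate}

The first step has a consequence for the congruence subgroup problem.

\begin{Theorem}\label{thm:spatial}
Let $f$ and $g$ be non-exceptional post-critically finite rational maps. Every isomorphism $\IMG(f)\to\IMG(g)$ is induced by a homeomorphism between the boundaries of the trees. Hence it maps congruence subgroups to congruence subgroups, and it induces an isomorphism of the congruence kernels.
\end{Theorem}

For groups already known to be weakly branch, statements of this kind go back to Rubin \cite{Rubin} and Lavreniuk--Nekrashevych \cite{LN}. Garrido proved the invariance of the congruence kernel for branch groups \cite{Garrido}. Our argument assumes no branching.

\subsection*{Organization}
Section \ref{sec:prelim} fixes notation and collects the facts from dynamics that we use. Sections \ref{sec:separation} and \ref{sec:action} carry out step (1) and prove Theorem \ref{thm:spatial}. Sections \ref{sec:faces} and \ref{sec:loops} carry out steps (2) and (3). Theorems \ref{thm:main}, \ref{thm:mostow} and \ref{thm:iff} are proved in Section \ref{sec:proofs}.

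\section{Preliminaries}\label{sec:prelim}

\subsection{General notation}
Distances, lengths and areas on $\CC$ are spherical. For a round disk $D$, the concentric disk of twice the radius is $2D$. The \emph{$\eps$-complexity} of a path is the least number of subpaths of diameter at most $\eps$ into which it can be cut. We write $f^n$ for the $n$-th iterate of $f$.

\subsection{Post-critically finite maps}
Let $f$ be a rational map of degree $d\geq2$. Let $P=P_f$ be the set of critical values of all its iterates, which we assume finite, and let $J=J_f$. We use the following standard facts (see \cite[\S19]{Milnor}, \cite{DH} and \cite[\S6.4]{Nek05}).

Let $\nu(z)$ be the least common multiple of the local degrees of all $f^n$ at all points of $f^{-n}(z)$. It is infinite exactly when $z$ lies on a cycle containing a critical point. These cycles lie in the Fatou set and attract all of it, so $J=\CC$ exactly when $\nu$ is finite everywhere. The set $J$ is path-connected. The orbifold $(\CC,\nu)$ is Euclidean if $f$ is exceptional. Otherwise it is hyperbolic, and $|P|\geq3$. Since $f$ expands the orbifold metric, for every compact $K\subset\CC\setminus P$ there are $C>0$ and $\rho<1$ such that
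\begin{equation}\label{eq:shrink}
\text{every $f^n$-lift of a path of length $L$ in $K$ has length at most } C\rho^nL.
\end{equation}

The measure of maximal entropy $\mu_f$ has support $J$, no atoms and continuous local potentials, and it satisfies $f^*\mu_f=d\,\mu_f$. We need the following case of a theorem of Levin.

\begin{Theorem}[{\cite{Levin}; see also \cite{LP}}]\label{thm:levin}
Let $f$ be non-exceptional and let $D$ be a disk centered at a point of $J$. Let $\mathcal F$ be a normal family of meromorphic functions on $D$ with no constant limit function. If $\sigma^{-1}(J)=J\cap D$ and $\sigma^*\mu_f=\mu_f|_D$ for all $\sigma\in\mathcal F$, then $\mathcal F$ is finite.
\end{Theorem}

\subsection{Iterated monodromy groups}
Fix $t\notin P$. The boundary of the tree of preimages is the Cantor set
$$X=X_f=\{(x_n)_{n\geq0}: x_0=t,\ f(x_{n+1})=x_n\}.$$
For $u\in f^{-n}(t)$, the set $[u]=\{x_n=u\}$ is a \emph{cylinder of level $n$}. It is naturally the space of backward orbits of $u$. A path in $\CC\setminus P$ induces, by lifting, a homeomorphism between the spaces of backward orbits of its endpoints. The loops at $t$ induce the group $G=\IMG(f)$.

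The group $G$ is transitive on the cylinders of each level, so the uniform measure $\mu$ is the only invariant probability measure on $X$. Let $\oG$ be the closure of $G$ in the automorphism group of the tree. We denote the stabilizers of level $n$ in $G$ and $\oG$ by $\St_G(n)$ and $\oG(n)$. A \emph{congruence subgroup} of $G$ is one that contains some $\St_G(n)$, and the \emph{congruence kernel} is the kernel of the map from the profinite completion of $G$ to $\oG$. The closure of a finite-index subgroup of $G$ is open, so it has finitely many orbits on $X$, all of them clopen.

A path from $t$ to $u\in f^{-n}(t)$ induces a homeomorphism $\alpha\colon X\to[u]$, which we call a \emph{chart of level $n$}. Let $\BB_f^n$ be the set of these charts. Then $\BB_f^0=G$ and $\BB_f^n\BB_f^{n'}\subset\BB_f^{n+n'}$, and two charts with the same image differ by right multiplication by an element of $G$. Every path between points of $f^{-n}(t)$ can be perturbed to avoid $f^{-n}(P)$, and it is then the lift of a loop. Therefore
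\begin{equation}\label{eq:transitive}
\BB_f^n=G\alpha\quad\text{for every }\alpha\in\BB_f^n,
\end{equation}
and the stabilizer of $[u]$ induces on $[u]$ exactly the group $\alpha G\alpha^{-1}$.

The set $\BB_f^1$ is the permutational bimodule of \cite{Nek05}. We say that the self-similar actions of $f$ and $g$ are \emph{equivalent} if a homeomorphism $X_f\to X_g$ conjugates $\IMG(f)$ to $\IMG(g)$ and $\BB_f^1$ to $\BB_g^1$. By \cite[Theorem 6.4.4]{Nek05}, the limit dynamical system of the bimodule is $(J_f,f)$. Hence maps with equivalent self-similar actions are topologically conjugate on their Julia sets. Passing from $f$ to $f^k$ keeps $X$ and $G$, and replaces $\BB_f^1$ by $\BB_f^k$.

A \emph{block} is a non-empty clopen set $\Sigma\subset X$ whose $G$-translates are pairwise equal or disjoint. Its stabilizer has index $1/\mu(\Sigma)$. Since $G$ is finitely generated, there are only finitely many blocks of measure larger than a given positive number.

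\subsection{Schreier graphs and their faces}
From now on $f$ is non-exceptional. Choose an embedded bouquet $\Gamma_0\subset\CC\setminus P$ of loops at $t$, made of finitely many circular arcs, with exactly one point of $P$ in each complementary component. The graph
$$\Gamma_n=\Gamma_n(f)=f^{-n}(\Gamma_0)$$
is the Schreier graph of $G$ on level $n$. It is connected, and each of its faces $\Delta$ is a disk containing exactly one point of $f^{-n}(P)\supset P$. We write $\partial\Delta$ both for the closed walk around $\Delta$ and for its image. By \eqref{eq:shrink}, the edges of $\Gamma_n$ become uniformly small and uniformly close to $J$ as $n\to\infty$.

Let $a_p\in G$ be given by the boundary walk of the face of $\Gamma_0$ that contains $p\in P$. We call the conjugates of powers of the $a_p$ \emph{peripheral}. The cycles of $a_p$ on level $n$ correspond to the points $z\in f^{-n}(p)$, and the length $\ell$ of a cycle is the local degree of $f^n$ at $z$. If $z\notin P$, then $a_p^\ell$ is the identity on the cylinders of this cycle.

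\begin{Lemma}\label{lem:lc}
For every $\eps>0$ there is $N$ such that, for all large $n$, the graph $\Gamma_n$ is a union of at most $N$ connected subgraphs of diameter at most $\eps$. Moreover, if $P\cap J=\emptyset$, then $\pi_1(J)\to\pi_1(\CC\setminus P)$ is onto.
\end{Lemma}

\begin{proof}
The map $\pi_1(\Gamma_1)\to\pi_1(\CC\setminus P)$ is onto. So the inclusion of $\Gamma_0$ is homotopic in $\CC\setminus P$, with tracks of bounded length, to a map $\iota_0\colon\Gamma_0\to\Gamma_1$. Lifting the homotopy gives maps $\iota_i\colon\Gamma_i\to\Gamma_{i+1}$ that move points by $O(\rho^i)$. The composition $\iota_{i,n}=\iota_{n-1}\cdots\iota_i$ also moves points by $O(\rho^i)$.

Every point of $\Gamma_1$ is joined to $\iota_0(t)$ by a path of bounded length in $\Gamma_1$. Lifting it, we join any point of $\Gamma_{i+1}$ to $\iota_i(v)$, for some vertex $v$ of $\Gamma_i$, by a path of diameter $O(\rho^i)$ in $\Gamma_{i+1}$. The image of this path under $\iota_{i+1,n}$ also has diameter $O(\rho^i)$. Concatenating for $i=n-1,\dots,j$, we join any point of $\Gamma_n$ to one of the $d^j$ points of $\iota_{j,n}(f^{-j}(t))$ by a path of diameter $O(\rho^j)$ in $\Gamma_n$. The first statement follows by fixing a large $j$.

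The maps $\iota_{0,n}$ and the concatenated homotopies converge uniformly, and the limit map takes values in $J$. If $P\cap J=\emptyset$, the limiting homotopy avoids $P$. This gives the second statement.
\end{proof}

Let $K_f$ be the complement of small open disks around the points with $\nu=\infty$, chosen so that $\Gamma_0\subset K_f$ and $f^{-1}(K_f)\subset K_f$. Then $K_f$ contains every $\Gamma_n$.

\begin{Lemma}\label{lem:finite}
There is $\eps_f>0$ such that, for each $N$, the loops at $t$ in $K_f\setminus P$ of $\eps_f$-complexity at most $N$ represent only finitely many elements of $G$.
\end{Lemma}

\begin{proof}
We have $a_p^{\nu(p)}=1$ whenever $\nu(p)$ is finite. So $G$ is a quotient of the orbifold fundamental group, which acts properly on the hyperbolic plane. Cover $K_f$ by finitely many disks whose closures contain at most one point of $P$ and no point with $\nu=\infty$. The components of their preimages in the hyperbolic plane have bounded diameter. If $\eps_f$ is smaller than a Lebesgue number of this cover, the loops in question lift to paths of diameter $O(N)$.
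\end{proof}

\section{Separation of boundary points}\label{sec:separation}

For $c\in G$, let $I(c)$ be the interior of the set of fixed points of $c$ in $X$, and put $I_\infty(c)=\bigcup_{k\geq1}I(c^k)$.

\begin{Lemma}\label{lem:separate}
For any two distinct points $\xi,\eta\in X$ there is a peripheral element $c$ with $\xi\in I(c)$ and $c\eta\neq\eta$. In particular, only the identity map of $X$ commutes with all of $G$.
\end{Lemma}

\begin{proof}
Write $\xi=(x_n)$ and $\eta=(y_n)$. Let $\sigma_n$ be the germ at $x_n$ determined by $f^n\circ\sigma_n=f^n$ and $\sigma_n(x_n)=y_n$. Let $C_n\subset\CC\times\CC$ be the irreducible algebraic curve containing its graph. The map $f\times f$ sends $C_{n+1}$ onto $C_n$, and $C_0$ is the diagonal. A curve that occurs twice in this sequence is periodic and eventually maps to the diagonal, so it is the diagonal. Since $x_n\neq y_n$ for large $n$, there are infinitely many distinct curves $C_n$.

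Suppose that no element $c$ as in the statement exists. The germ $\sigma_n$ can be continued along every loop $\gamma$ at $x_n$ in $\CC\setminus f^{-n}(P)$. It returns to itself if the element $c$ represented by $f^n(\gamma)$ fixes $y_n$. Let $\gamma$ be freely homotopic to a small circle around a point of $f^{-n}(P)\setminus P$. Then $c$ is peripheral and is the identity on $[x_n]$, so it fixes $\eta$. Therefore $\sigma_n$ extends to a meromorphic function on the universal cover of $\CC\setminus P$.

Fix a disk $D\subset\CC\setminus P$ centered on $J$ with $\mu_f(D)<1/2$. For each $n$ we obtain a meromorphic function on $D$, still called $\sigma_n$, whose graph lies in $C_n$. From $f^n\circ\sigma_n=f^n$ we get $\sigma_n^{-1}(J)=J\cap D$ and $\sigma_n^*\mu_f=\mu_f|_D$. Thus $\mu_f(\sigma_n(D))<1/2$. As $\mu_f$ has no atoms, each $\sigma_n$ omits three values whose mutual distances are bounded below independently of $n$. So the family is normal.

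If a subsequence converged to a constant $w$, take a continuous potential $U$ of $\mu_f$ near $w$. The potentials $U\circ\sigma_n$ of $\mu_f$ would converge to a constant on compact subsets of $D$, giving $\mu_f(D)=0$. This is false. By Theorem \ref{thm:levin} there are finitely many $\sigma_n$, hence finitely many $C_n$, a contradiction.

For the last assertion, a map commuting with $G$ sends $\xi$ to a point fixed by the stabilizer of $\xi$.
\end{proof}

\begin{Lemma}\label{lem:notclosed}
There is $c\in G$ such that $I(c)$ or $I_\infty(c)$ is not closed.
\end{Lemma}

\begin{proof}
Otherwise compactness gives $k_0$ with $I_\infty(a_p)=I(a_p^{k_0})$ for all $p$. Then $I(a_p^k)=I(a_p^{\gcd(k,k_0)})$ for $k\neq0$, so the sets $I(a_p^k)$ form a finite family of clopen sets. For some $n$, these sets and their translates are unions of cylinders of level $n$. Two distinct points of one such cylinder contradict Lemma \ref{lem:separate}.
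\end{proof}

\begin{Lemma}\label{lem:factor}
Let $L\leq G$ have finite index, and let $W\subset X$ be an orbit of its closure. Suppose that $L$ contains every $c\in G$ with $I(c)\cap W\neq\emptyset$. Then every closed $L$-invariant equivalence relation $R$ on $W$ is either equality or has finitely many classes.
\end{Lemma}

\begin{proof}
Let $Z$ be an inverse limit of finite transitive $G$-sets, with its invariant probability measure. Let $\ell_p(z)$ be the length of the $a_p$-orbit of $z$, and define
$$\kappa(Z)=2-|P|+\sum_{p\in P}\int_Z\frac1{\ell_p},\qquad\text{where }1/\infty=0.$$
If $Z$ is finite, then $|Z|\kappa(Z)$ is the Euler characteristic of the associated connected branched cover of the sphere. It is at most $2$, and it equals $2$ for $Z=f^{-n}(t)$. By monotone convergence, $\kappa(Z)\leq0$ when $Z$ is infinite, and $\kappa(X)=0$.

Almost every $\xi\in X$ with $\ell_p(\xi)=\ell<\infty$ lies in $I(a_p^\ell)$. Indeed, on every sufficiently deep level $n$, an exception lies over a cycle of length $\ell$ that corresponds to a point of $P$. These cycles have total measure at most $\ell|P|d^{-n}$.

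Consider the induced space $\widetilde W=G\times_LW$, which maps to $X$ by $[\gamma,\xi]\mapsto\gamma\xi$. If $\gamma\xi\in I(c)$, then $\gamma^{-1}c\gamma\in L$, and so $c$ fixes $[\gamma,\xi]$. Hence this map preserves each $\ell_p$ almost everywhere, and $\kappa(\widetilde W)=0$.

Suppose that $W/R$ is infinite, and put $Z=G\times_L(W/R)$. The projection $\widetilde W\to Z$ does not increase $\ell_p$, while $\kappa(Z)\leq0=\kappa(\widetilde W)$. So it preserves each $\ell_p$ almost everywhere. Consequently a peripheral element fixes almost every point of $\widetilde W$ whose image in $Z$ it fixes.

Now let $\xi\neq\eta$ be $R$-equivalent and take $c$ from Lemma \ref{lem:separate}. Then $c\in L$. The map $W\to W/R$ is a map of homogeneous spaces of a compact group, so it is open. Hence $c$ fixes the images of all points near $\eta$. It moves all of these points, which is a contradiction.
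\end{proof}

\section{Reconstruction of the action}\label{sec:action}

We now study closed subgroups with open normalizer. These are the locally normal subgroups of \cite{CRW}.

\begin{Lemma}\label{lem:open}
Let $N$ be a closed subgroup of $\oG$ normalized by $\oG(n)$, and let $W$ be an orbit of $\oG(n)$. Then either $N\cap\oG(m)$ acts trivially on $W$ for some $m$, or the $N$-orbit of every point of $W$ is open.
\end{Lemma}

\begin{proof}
We may replace $N$ by $N\cap\oG(n)$. Call two closed $\oG(n)$-invariant equivalence relations on $W$ \emph{locally equal} if they agree inside every cylinder of some level contained in $W$. Since $\oG(n)$ is transitive on $W$, it is enough that they agree inside one cylinder.

The stabilizer of $W$ in $G$ acts on these relations, and $\St_G(n)$ acts trivially. Let $R$ be the orbit relation of $N$. Let $L$ consist of the elements of this stabilizer that send $R$ to a locally equal relation. If $c\in G$ is the identity on a cylinder in $W$, then $c$ preserves $W$, because $\oG(n)$ is normal, and $c\in L$. The intersection $R'$ of the finitely many $L$-translates of $R$ is $L$-invariant and locally equal to $R$. By Lemma \ref{lem:factor}, either $R'$ is equality or its classes are open. These cases give the two alternatives.
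\end{proof}

\begin{Lemma}\label{lem:commute}
Let $N_1,N_2$ be closed normal subgroups of $\oG(n)$, both with infinite orbit at $\xi\in X$. Then $[N_1,N_2]$ has infinite orbit at $\xi$.
\end{Lemma}

\begin{proof}
Suppose not. By Lemma \ref{lem:open}, after intersecting $N_1$ and $N_2$ with a deeper level stabilizer, they commute on $\oG(n)\xi$ and have open orbits there. An element of $N_1$ that fixes a point of this set fixes its $N_2$-orbit pointwise. Increase $n$ until $W=\oG(n)\xi$ lies in $N_2\xi$, and put $N=N_1\cap\oG(n)$. Then $N$ is normal in $\oG(n)$, each $N(m)=N\cap\oG(m)$ has open orbits on $W$, and
\begin{equation}\label{eq:free}
\text{an element of $N$ with a fixed point in $W$ is the identity on $W$.}
\end{equation}
We show that $I_\infty(c)\cap W$ and $I(c)\cap W$ are closed for every $c\in G$. Since finitely many translates of $W$ cover $X$, this contradicts Lemma \ref{lem:notclosed}.

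Suppose that $I_\infty(c)$ meets $W$. Replacing $c$ by a power, we may assume that $c\in\oG(n)$ and that $c$ is the identity on a cylinder $U\subset W$ of level $m$. For $b\in N(m)$, the commutator $[c,b]\in N$ is the identity on $U$, hence on $W$. So $I_\infty(c)\cap W$ is a union of $N(m)$-orbits, and it is closed.

Now let $c\in G$ be any element that is the identity on a cylinder $U\subset W$ of level $m$, and let $\zeta\in W$ lie in the closure of $I(c)$. Choose $h\in\oG(n)$ with $\zeta\in U'=h^{-1}U$. Put $h_1=chc^{-1}$ and $s=h^{-1}h_1$, both in $\oG(n)$. For $b\in N(m)$, the element $b_1=h_1bh_1^{-1}$ preserves $U$. Hence $hc^{-1}bch^{-1}=c^{-1}b_1c$ agrees with $b_1$ on $U$, that is,
$$c^{-1}bc=sbs^{-1}\quad\text{on }U'.$$
The set $U'\cap I(c)$ contains a cylinder, of level $m'\geq m$ say. For $b\in N(m')$ we have $sbs^{-1}=b$ on that cylinder, and hence on $W$ by \eqref{eq:free}. So $c$ commutes with $N(m')$ on $U'$. Since $c$ fixes $\zeta$, it fixes the open set $N(m')\zeta$ pointwise. Thus $\zeta\in I(c)$.
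\end{proof}

Taking $N_1=N_2=\oG(n)$ shows that $G$ is not virtually abelian. Groups of exceptional maps are quotients of Euclidean orbifold groups, so they are virtually abelian. Hence a map whose group is isomorphic to $G$ is non-exceptional.

For a cylinder $U$, let $\Fix(U)\leq G$ be its pointwise stabilizer. It is normalized by a subgroup of finite index. By Lemma \ref{lem:open}, any subgroup $F\leq G$ with a finite-index normalizer has the following property:
\begin{itemize}
\item[$(\ast)$] The points with finite $F$-orbit form a clopen set, on which a finite-index subgroup of $F$ acts trivially. Every other $F$-orbit has open closure.
\end{itemize}
Write $\xi\succ\eta$ if $\Fix(U)\eta$ is finite for every cylinder $U$ containing $\xi$. This relation is reflexive and $G$-invariant. By $(\ast)$, it is also closed and transitive.

\begin{Lemma}\label{lem:control}
If $\xi,\eta\in X$ and $\xi\succ\eta$, then $\xi=\eta$.
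\end{Lemma}

\begin{proof}
The set $\{\gamma\in\oG:\xi\succ\gamma\xi\}$ is a closed subsemigroup of a compact group, so it is a subgroup. Hence $\succ$ is an equivalence relation. If it is not equality, Lemma \ref{lem:factor} with $L=G$ gives $n$ such that each cylinder $V$ of level $n$ lies in one class.

Suppose that $c$ is the identity on a cylinder $U\subset V$. By $(\ast)$, the group $\Fix(U)$ induces a finite group on $V$. So $c|_V$ has finite order, and it commutes with a finite-index subgroup of $\St_G(n)$. Its fixed set is closed and invariant under that subgroup, hence clopen. It follows that, for all $c\in G$ and all $V$, the set $I(c)\cap V$ is closed and $I_\infty(c)\cap V$ is $\emptyset$ or $V$. This contradicts Lemma \ref{lem:notclosed}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:spatial}]
Through the isomorphism, one group $G$ acts faithfully on both $X_f$ and $X_g$. Define $\succ$ on $X_f\sqcup X_g$ by the same rule as before. Property $(\ast)$ holds for both actions, so the relation is again closed, invariant and transitive.

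Let $\eta\in X_g$. We claim that $\xi\succ\eta$ for some $\xi\in X_f$. Otherwise $X_f$ is covered by cylinders $U_1,\dots,U_r$ with every $\Fix(U_i)\eta$ infinite. Let $H$ be a finite-index subgroup that preserves each $U_i$. Shrinking it, we may assume that its closure in the action on $X_g$ is a level stabilizer. The groups $N_i=H\cap\Fix(U_i)$ are normal in $H$. Applying Lemma \ref{lem:commute} repeatedly to their closures, we find that $[\dots[N_1,N_2],\dots,N_r]$ has infinite orbit at $\eta$. But this group lies in $\bigcap_iN_i=1$. The claim follows.

By symmetry there is $\eta'\in X_g$ with $\eta'\succ\xi$, and $\eta'=\eta$ by Lemma \ref{lem:control}. The same holds with $f$ and $g$ exchanged. By transitivity and Lemma \ref{lem:control}, the pairs with $\xi\succ\eta\succ\xi$ form the graph of a bijection $X_f\to X_g$. The graph is closed and invariant, so the bijection is an equivariant homeomorphism. The partition of either space into cylinders of a given level is refined by the cylinders of some level of the other. This gives the statements about congruence subgroups and kernels.
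\end{proof}

The homeomorphism sends cylinders to blocks, but perhaps not to cylinders. The next lemma limits the discrepancy. It is a statement about decompositions of iterates, analogous to the results of \cite{MZ} for polynomials and of \cite{Pakovich} for tame rational functions.

\begin{Lemma}\label{lem:sandwich}
There is $k_0$ such that every block $\Sigma\subset X$ lies in a cylinder of measure at most $k_0\mu(\Sigma)$.
\end{Lemma}

\begin{proof}
Pull $\Sigma$ back by a chart onto the smallest cylinder containing it. It is then enough to bound from below the measure of a block that contains two points $\xi,\eta$ in different cylinders of level $1$.

For such a pair, Lemma \ref{lem:control} and $(\ast)$ give a cylinder $U\ni\xi$ such that the closure $O$ of $\Fix(U)\eta$ is open. A block that meets $U$ is invariant under $\Fix(U)$. If it also meets $O$, it therefore contains $O$. Finitely many sets $U\times O$ cover the compact set of pairs under consideration.
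\end{proof}

\section{Images of faces}\label{sec:faces}

In this section and the next, $f$ and $g$ are non-exceptional maps with isomorphic groups. By Theorem \ref{thm:spatial} we identify $X_f=X_g=X$ and $\IMG(f)=\IMG(g)=G$. For the moment we also assume that
\begin{equation}\label{eq:assume}
J_g\neq\CC\quad\text{or}\quad J_f=\CC.
\end{equation}

By Lemma \ref{lem:sandwich}, for every $n$ there is $m=m(n)$ such that each $f$-cylinder of level $n$ lies in a $g$-cylinder of level $m$ of at most $k_0$ times its measure. Inclusion of cylinders is an equivariant map from the vertices of $\Gamma_n(f)$ to those of $\Gamma_m(g)$, and it is at most $k_0$-to-one. Fix a map $q\colon\Gamma_0(f)\to\Gamma_0(g)$ that sends each loop to an edge path representing the same element of $G$. By equivariance, the vertex map extends to
$$q_n\colon\Gamma_n(f)\to\Gamma_m(g),\qquad g^m\circ q_n=q\circ f^n.$$
Let $\lambda$ bound the word lengths of each of the two generating sets of $G$ in terms of the other. Then $q_n$ sends edges to paths of at most $\lambda$ edges.

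\begin{Lemma}\label{lem:lift}
Let $Z$ be a connected subgraph of $\Gamma_m(g)$. The vertices that $q_n$ sends into $Z$ are covered by at most $k_0$ connected subgraphs of $\Gamma_n(f)$ whose images lie within graph distance $\lambda^2$ of $Z$.
\end{Lemma}

\begin{proof}
The Schreier graph of the $f$-cylinders of level $n$, taken with the generators coming from $g$, covers $\Gamma_m(g)$ with degree at most $k_0$. The preimage of $Z$ in it has at most $k_0$ components. Replace each of their edges by a path of at most $\lambda$ edges in $\Gamma_n(f)$.
\end{proof}

For a face $\Delta$ of $\Gamma_n(f)$, put $w(\Delta)=\diam q_n(\partial\Delta)$.

\begin{Proposition}\label{prop:faces}
The following bounds hold uniformly in $n$.
\begin{enumerate}
\item For each $\eps>0$, the paths $q_n(\partial\Delta)$ have bounded $\eps$-complexity.
\item The sum of $w(\Delta)^2$ over all faces of $\Gamma_n(f)$ is bounded.
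\end{enumerate}
\end{Proposition}

\begin{proof}
Given $\eps$, use Lemma \ref{lem:lc} and \eqref{eq:shrink} to choose $N$ and $m_0$ such that, for all $i\geq m_0$:
\begin{itemize}
\item $\Gamma_i(g)$ lies within $\eps$ of $J_g$;
\item its paths of at most $\lambda^2$ edges have diameter at most $\eps/100$;
\item it is covered by $N$ connected subgraphs of diameter at most $\eps/100$.
\end{itemize}
We may assume $m>m_0$, as this excludes only finitely many $n$.

(1) By Lemma \ref{lem:lift}, the vertices of $\Gamma_n(f)$ are covered by $k_0N$ connected subgraphs whose images have diameter at most $3\eps/100$. Call them \emph{cells}. Walk once around $\Delta$ from a vertex $v_0$. Let $v_{i+1}$ be the first vertex after $v_i$ whose image is at distance more than $\eps/4$ from $q_n(v_i)$. These vertices cut $q_n(\partial\Delta)$ into paths of diameter at most $\eps$.

Label the step from $v_i$ to $v_{i+1}$ by a pair of cells $(Z,Z')$ with $v_i\in Z$ and $v_{i+1}\in Z'$. These cells are disjoint. If two steps had the same label, the walk would visit $Z,Z',Z,Z'$ in this order. Join the two visits to $Z$ by an arc through $\Delta$, and likewise for $Z'$, so that the arcs cross once. Closing them up inside $Z$ and $Z'$ gives two closed curves on the sphere that meet in a single transverse crossing. This is impossible, so there are at most $(k_0N)^2$ steps.

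(2) We use a second consequence of planarity:
\begin{equation}\label{eq:k33}
\text{at most two faces touch three given disjoint connected subgraphs.}
\end{equation}
Indeed, three such faces would give a planar drawing of $K_{3,3}$.

Cover $J_g$ by finitely many small disks $D$ centered on $J_g$, such that $2D$ meets $P_g$ at most in its center. Let $U'$ be a component of $g^{-j}(2D)$. Identify $2D$ with the unit disk by a M\"obius map sending its center to $0$. Then $U'$ has a Riemann map $\chi$ with $g^j(\chi(z))=z^\delta$, where $\delta\leq\nu_0=\max_{J_g}\nu_g$. In particular, $U=U'\cap g^{-j}(D)$ is connected. Let $\mathcal U_j$ be the family of all these sets $U$.

Let $L\geq1$ be a Lipschitz constant for $g$. Take $\eps$ smaller than the radii of the disks, and so small that any set of diameter at most $L\eps$ within $\eps$ of $J_g$ lies in one of the disks $D$. The \emph{generation} of $\Delta$ is the least $j\leq m-m_0$ with $\diam g^j(q_n(\partial\Delta))>\eps$, or $m-m_0$ if there is no such $j$.

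A face of generation $0$ has three vertices whose images are at mutual distance more than $\eps/3$. It therefore touches three disjoint cells. By \eqref{eq:k33}, there are at most $2(k_0N)^3$ such faces.

If $\Delta$ has generation $j\geq1$, then $g^j(q_n(\partial\Delta))$ has diameter at most $L\eps$. So $q_n(\partial\Delta)\subset U$ for some $U\in\mathcal U_j$. We claim that, for given $j$ and $U$, the number of such faces is bounded.

If $j=m-m_0$, then $U$ contains at most $\nu_0(\deg g)^{m_0}$ vertices of $\Gamma_m(g)$. Each is the image of at most $k_0$ vertices, and each of these lies on boundedly many faces.

If $j<m-m_0$, consider the $N$ small subgraphs that cover $\Gamma_{m-j}(g)$. Those that meet $D$ lie in $2D$, and each has at most $\nu_0$ preimage components in $U'$. By Lemma \ref{lem:lift}, the vertices sent into $U$ are covered by $k_0\nu_0N$ connected subgraphs whose images under $g^j\circ q_n$ have diameter at most $3\eps/100$. As before, each of our faces touches three of them that are disjoint. Now \eqref{eq:k33} proves the claim. Consequently
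\begin{equation}\label{eq:sum}
\sum_\Delta w(\Delta)^2\leq C+C\sum_j\sum_{U\in\mathcal U_j}(\diam U)^2,
\end{equation}
where $j$ runs over the positive generations that occur.

Each map $\chi$ is univalent and omits two points of $P_g$, since $U'$ contains at most one point of $g^{-j}(P_g)\supset P_g$. By Koebe's theorem, its spherical derivative has uniformly bounded distortion on each compact subset of the unit disk. So, for any fixed choice of disks $D'\subset D$,
$$(\diam U)^2\leq C'\area(U\cap g^{-j}(D')).$$
The inner sum in \eqref{eq:sum} is thus at most $C'\sum_D\area g^{-j}(D')$.

If $J_g\neq\CC$, take $D'$ to be a small disk around a non-periodic point of the Fatou set. It is disjoint from all its forward images, so the sets $g^{-j}(D')$ are pairwise disjoint. Hence \eqref{eq:sum} is bounded.

Otherwise $J_f=\CC$, by \eqref{eq:assume}. Then $\nu_f$ is finite, so the faces of $\Gamma_n(f)$ have boundedly many edges. The edges of $\Gamma_{m-j}(g)$ shrink as $m-j$ grows, so only boundedly many generations occur. Again \eqref{eq:sum} is bounded.
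\end{proof}

We may take $g=f$, $m=n$ and $q_n$ the identity, in which case \eqref{eq:assume} is automatic. So both conclusions of Proposition \ref{prop:faces} also hold for the walks $\partial\Delta$ themselves.

\section{Loops of bounded complexity}\label{sec:loops}

Choose a graph $\Xi\subset\CC\setminus P_f$ made of circular arcs, consisting of $t$ and one other vertex joined by $|P_f|$ edges, with one point of $P_f$ in each complementary region. Let $\omega_1,\dots,\omega_r$ be the loops that leave $t$ along one edge of $\Xi$ and return along another. They generate $\pi_1(\CC\setminus P_f,t)$.

\begin{Proposition}\label{prop:loops}
For every $\eps>0$ there is $N$ with the following property. For every $n$ there are a vertex $u$ of $\Gamma_n(f)$, a path $\delta$ from $t$ to $u$ in $\CC\setminus P_f$, and loops $\gamma_1,\dots,\gamma_r$ at $u$ in $\Gamma_n(f)$, such that:
\begin{enumerate}
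\item $\delta\gamma_i\delta^{-1}$ is homotopic to $\omega_i$ in $\CC\setminus P_f$;
\item $q_n(\gamma_i)$ has $\eps$-complexity at most $N$.
\end{enumerate}
\end{Proposition}

\begin{proof}
All bounds below are independent of $n$. Let $\Xi'$ be the image of $\Xi$ under a rotation chosen uniformly from a small connected neighborhood of the identity. We take the neighborhood so small that $\Xi'$ always stays at distance at least $r_0>0$ from $P_f$.

The $s$-neighborhood of $\Xi$ has area $O(s)$, so $\Xi'$ meets a compact set $E$ with probability $O(\diam E)$. By the Cauchy--Schwarz inequality, the expectation of
\begin{equation}\label{eq:hit}
\sum_{\Delta:\ \partial\Delta\cap\Xi'\neq\emptyset}w(\Delta)
\end{equation}
is at most a constant times
$$\Big(\sum_\Delta(\diam\partial\Delta)^2\Big)^{1/2}\Big(\sum_\Delta w(\Delta)^2\Big)^{1/2}.$$
Both factors are bounded by Proposition \ref{prop:faces}. Since both graphs are semialgebraic, $\Xi'\cap\Gamma_n(f)$ is almost surely finite. Fix a rotation for which it is finite and \eqref{eq:hit} is bounded.

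The graph $\Xi'$ is not contained in a face, since a face is a disk with at most one point of $P_f$ and $|P_f|\geq3$. Choose $z\in\Xi'\cap\Gamma_n(f)$. Move the base point from $t$ to $\Xi'$ along the rotation, and then to $z$ along an edge. Each $\omega_i$ becomes a product of at most two simple closed curves in $\Xi'$ through $z$. Let $\gamma$ be one of these curves. We homotope it into $\Gamma_n(f)$, keeping $z$ fixed and avoiding $P_f$.

The intersections with $\Gamma_n(f)$ cut $\gamma$ into crosscuts of faces. A crosscut is simple and its face contains at most one point of $P_f$. So it is homotopic to an arc of the boundary walk that makes at most one full turn. However, $\gamma$ may cross the same face many times, and we must remove these repetitions.

Cut $\gamma$ into boundedly many segments of diameter at most $r_0/3$. By Proposition \ref{prop:faces}, we can cut each walk $\partial\Delta$ into boundedly many pieces of diameter at most $r_0/3$. Label each crosscut by its face, by a piece of that face containing its initial point, and by the segment containing its initial point.

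Take the first crosscut, and the last crosscut with the same label. The part of $\gamma$ between their initial points lies in one segment. Replace it by an arc of the piece. This does not change the homotopy class, because the segment and the piece lie in one disk of radius $2r_0/3$ that misses $P_f$. Next, replace that last crosscut by an arc of the boundary walk. Repeat with the rest of $\gamma$.

Each label is used at most once. So the resulting loop is a concatenation of arcs of boundary walks, with boundedly many arcs for each face that occurs in \eqref{eq:hit}. The diameters of the $q_n$-images of these arcs therefore have bounded sum. Only boundedly many of them exceed $\eps/2$, and each of those has bounded $\eps$-complexity by Proposition \ref{prop:faces}(1). The others can be grouped into boundedly many consecutive runs of diameter at most $\eps$. Thus the image of the loop has bounded $\eps$-complexity.

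Finally, move the base point from $z$ to a vertex $u$ along an edge of $\Gamma_n(f)$. This adds two arcs of boundary walks to each loop.
\end{proof}

\section{Proofs of the rigidity theorems}\label{sec:proofs}

\begin{Proposition}\label{prop:finite}
In the setting of Section \ref{sec:faces}, there is a finite set $\mathcal E$ of embeddings $X\to X$ such that, for every $n$,
$$\BB_f^n=\BB_g^{m(n)}e\quad\text{for some }e\in\mathcal E.$$
The image of each $e\in\mathcal E$ is a block, and $eGe^{-1}$ is the group induced on this block by its stabilizer.
\end{Proposition}

\begin{proof}
Apply Proposition \ref{prop:loops} with $\eps=\eps_g$ from Lemma \ref{lem:finite}. Let $\alpha\in\BB_f^n$ be the chart given by $\delta$, and let $s_i\in G$ be represented by $\omega_i$. Put $m=m(n)$ and $v=q_n(u)$. Join the base point of $g$ to $v$ by a path of bounded $\eps$-complexity in $K_g\setminus P_g$, and let $\beta\in\BB_g^m$ be the corresponding chart. Conjugated by this path, the loops $q_n(\gamma_i)$ represent elements $b_i\in G$. By Lemma \ref{lem:finite}, they lie in a finite set that does not depend on $n$.

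The loops $f^n(\gamma_i)$ and $g^m(q_n(\gamma_i))=q(f^n(\gamma_i))$ represent the same element $c_i\in G$. It satisfies $c_i\alpha=\alpha s_i$ and $c_i\beta=\beta b_i$. Since $[u]\subset[v]$, the map $e=\beta^{-1}\alpha$ is defined, and
$$es_i=b_ie\qquad(1\leq i\leq r).$$
Its image $\Sigma=\beta^{-1}[u]$ is a block of measure at least $1/k_0$. The stabilizer of $[u]$ lies in that of $[v]$, so $eGe^{-1}$ is the group induced on $\Sigma$ by its stabilizer.

There are finitely many possibilities for $(\Sigma,b_1,\dots,b_r)$. If $e$ and $e'$ have the same data, then $e^{-1}e'$ commutes with $G$, so $e=e'$ by Lemma \ref{lem:separate}. Finally, \eqref{eq:transitive} gives $\BB_f^n=G\alpha=G\beta e=\BB_g^me$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The map $g$ is non-exceptional, as noted after Lemma \ref{lem:commute}. Assume \eqref{eq:assume} first.

Some $e\in\mathcal E$ occurs for infinitely many $n$. Let $\Sigma=e(X)$. Since $m(n)\to\infty$, there are $n,m$ and $k,l\geq1$ with
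$$\BB_f^n=\BB_g^me,\qquad\BB_f^{n+k}=\BB_g^{m+l}e,$$
where $l$ is so large that $\Sigma$ is a union of $g$-cylinders of level $l$.

Take $\alpha_0\in\BB_f^k$ and $\beta\in\BB_g^m$. Then $\beta e\alpha_0=\beta'e$ for some $\beta'\in\BB_g^{m+l}$. The image of $\beta'$ meets that of $\beta$, so it is contained in it. Hence $\beta_0=\beta^{-1}\beta'$ belongs to $\BB_g^l$, and
\begin{equation}\label{eq:conj}
e\alpha_0=\beta_0e.
\end{equation}
The cylinder $\beta_0(X)$ meets $\Sigma$, so it lies in $\Sigma$.

Let $t'$ be the base point of $g$. The set $\Sigma$ defines a block of imprimitivity for the monodromy action on $g^{-l}(t')$. By L\"uroth's theorem there are rational functions $A,B$ with $g^l=A\circ B$, and a point $z_0\in A^{-1}(t')$, such that this block is $B^{-1}(z_0)$. Put $F=B\circ A$. From $A\circ F^i\circ B=g^{l(i+1)}$ we see that $P_F\subset A^{-1}(P_g)$, so $F$ is post-critically finite.

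Take $z_0$ as the base point of $F$, and regard $X$ as the space of backward $g^l$-orbits of $t'$. The map $(z_i)\mapsto(A(z_i))$ is a homeomorphism $X_F\to\Sigma$, with inverse $(y_i)\mapsto(B(y_{i+1}))$. It turns lifting along a path in $\CC\setminus A^{-1}(P_g)$ into lifting along its image under $A$. The loops at $z_0$ are exactly the lifts of the loops at $t'$ that stabilize $\Sigma$. So $\IMG(F)$ is identified with the group induced on $\Sigma$ by its stabilizer, which is $eGe^{-1}$.

The chart $\beta_0$ is given by a path from $t'$ to some $y\in B^{-1}(z_0)$. Its lift under $A$ starting at $z_0$ ends at a point $z_1$ with $F(z_1)=B(y)=z_0$. So $\beta_0|_\Sigma$ is identified with an element of $\BB_F^1$. By \eqref{eq:conj} and \eqref{eq:transitive}, the map $e$ conjugates $\BB_f^k$ to $\BB_F^1$. The self-similar actions of $f^k$ and $F$ are therefore equivalent.

It remains to exclude the case $J_g=\CC\neq J_f$. Here \eqref{eq:assume} holds with $f$ and $g$ exchanged. By what we have proved, $J_g$ is then homeomorphic to $J_{B\circ A}=A^{-1}(J_f)$ for some decomposition $f^l=A\circ B$. This is impossible, because the sphere is not homeomorphic to a proper subset of itself.
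\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mostow}]
Let $\theta\colon J_f\to J_F$ conjugate $f^k$ to $F=B\circ A$. If $J_f$ is a carpet, we extend $\theta$ to the sphere as in \cite{BLM}. The Fatou components of both maps are Jordan domains whose diameters tend to zero. Their boundaries are exactly the non-separating Jordan curves of the carpets \cite{Whyburn}, so $\theta$ matches them. Since the maps are post-critically finite, there are Riemann maps of the components in which $f^k$ and $F$ are power maps. The exponents are the degrees on the boundary curves, so they agree on corresponding components. Radial extension of $\theta$ in these coordinates gives a conjugacy on the sphere.

So in both cases $f^k$ or $\bar f^k$ is conjugate to $F$ by an orientation-preserving homeomorphism of $\CC$. Since the orbifold is hyperbolic, Thurston's uniqueness theorem \cite{DH} shows that it equals $M\circ F\circ M^{-1}$ for a M\"obius map $M$. Replace $A$ by $A\circ M^{-1}$ and $B$ by $M\circ B$.
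\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:iff}]
If $g^l=A\circ B$ with $B=M\circ g^j$, then $B\circ A=M\circ g^l\circ M^{-1}$. So each of the stated conditions follows from $\IMG(f)\simeq\IMG(g)$, by Theorems \ref{thm:main} and \ref{thm:mostow}.

Conversely, an equivalence of self-similar actions or a conjugacy on the sphere clearly induces an isomorphism of the groups. In case (1), a conjugacy on the Julia sets shows that $f^k$ is locally injective on $J_f$. Hence neither Julia set contains critical or post-critical points. Choose corresponding base points in the Julia sets. By Lemma \ref{lem:lc}, each group is then the group of transformations of backward orbits induced by loops in the Julia set. The conjugacy identifies these two groups.
\end{proof}

We finish by justifying the claim about polynomials of prime degree $p$. A loop around $\infty$ permutes $g^{-l}(t')$ in a single cycle of length $p^l$. So there is only one system of blocks of each size $p^j$, namely the fibers of $g^j$. Hence every right factor of $g^l$ has the form $M\circ g^j$.

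\end{document}
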